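# Borel Summation and the Direct Monodromy Problem for the Two-Parameter Solutions of Painlevé I

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the direct monodromy problem for the two-parameter formal solution of Painlevé I that Iwaki constructed by topological recursion on an elliptic curve. When the Stokes graph of the curve has no saddle connection, we prove that this solution, its WKB wave matrix and the free energy are Borel summable. Each Stokes multiplier of the sum is an explicit sum of monomials, one for each Stokes curve. The summed partition function continues to an entire function, and its Fourier series converges to the tau function. At a single saddle connection summability fails, and the jump is given by the dilogarithm formula of Iwaki and Mariño. The large-genus asymptotics of the free energies follow.

## 1. Introduction

The first Painlevé equation
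$$\hbar^2\partial_t^2q=6q^2+t \tag{1.1}$$
has a two-parameter family of solutions, labelled by the Stokes multipliers of a rank-two linear system [FIKN, Kap]. The direct monodromy problem asks for these multipliers when the solution is specified by an asymptotic expansion.

For the power-series, or $0$-parameter, solution the answer is known. Its Borel summability is studied in [KaKo, AMNO1], and one-parameter transseries are covered by [Cos]. Alameddine, Marchal, Nikolaev and Orantin [AMNO2] computed the multipliers of the $0$-parameter Borel sums and identified them with the five tritronquée solutions. Alameddine, Laub and Marchal [ALM] extended that work to the $0$-parameter solutions of all six Painlevé equations. In both papers the spectral curve has geometric genus zero and the solution has no free constant. The two-parameter case is left open in [AMNO2].

The two-parameter formal solution is due to Iwaki [Iw1]. Let $F_g(t,\nu)$ be the topological recursion free energies of the curve
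$$y^2=4x^3+2tx+u(t,\nu),\qquad \oint_Ay\,dx=2\pi i\nu .$$
He proved that
$$\sum_{k\in\mathbb Z}e^{2\pi ik\rho/\hbar}Z(t,\nu+k\hbar),\qquad Z=\exp\sum_{g\ge0}\hbar^{2g-2}F_g, \tag{1.2}$$
is a formal tau function of (1.1). He also computed its Stokes multipliers, assuming Borel summability and a Voros connection formula. Iwaki and Mariño [IM, §2.2] conjectured that $Z$ is summable when the Stokes graph has no saddle connection, and that (1.2) then converges. From these assumptions they derived a formula for the Stokes automorphism. Summability and convergence are listed as open in [Iw2] and remain hypotheses in [IT]. Factorial upper bounds for $F_g$ are known [BEG].

We prove these statements.

1. In every saddle-free direction, the two-parameter solution is Borel summable. The Stokes multipliers of its sum are
$$s_k=-i\sum_{c\to k}X_{\gamma_c},\qquad X_{mA+nB}=(-1)^{m+n}e^{2\pi i(m\nu-n\rho)/\hbar}.$$
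Here $c$ runs over the Stokes curves ending in the $k$th direction at infinity, and $\gamma_c$ is the cycle lying over $c$ (Theorem 5.2). These data fill a dense open subset of the monodromy surface.
2. In the same directions $Z$ is Borel summable. Its sum is entire in $(t,\nu)$, and (1.2) converges to the tau function (Theorem 5.2). Iwaki's wave function is summable and obeys the Voros formula (Corollary 5.3).
3. In a direction with exactly one saddle connection, $Z$ is not summable and the Iwaki–Mariño formula holds (Theorem 6.1). This gives the large-genus behaviour of $F_g$ (Corollary 6.2).

The main difficulty is that, at fixed $\rho$, the formal solution is not a power series in $\hbar$. Its coefficients are theta functions of a fast phase $z$. If $z$ is made an independent variable, (1.1) becomes a partial differential equation, outside the scope of the summation theorems cited above.

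We therefore reverse the order of the argument in [AMNO2]. We hold $z$ fixed, let the conjectured monodromy depend on $\hbar$, and solve a Riemann–Hilbert problem on the Stokes graph. Rotating the graph gives Gevrey estimates on a sector of opening greater than $\pi$. A uniqueness theorem for formal tau functions then identifies the expansion with (1.2).

Several ingredients are borrowed. Theta-function and Airy parametrices are standard in nonlinear steepest descent [DZ, DKMVZ], and the leading elliptic asymptotics of (1.1) in terms of monodromy are in [KaKi]. The jumps on the Stokes graph are those of [Vor, GMN]; Hao and Neitzke [HN] use them to write tau functions as Fredholm determinants. The extension of the tau function to the monodromy surface is due to Lisovyy and Roussillon [LR], and its Fourier structure is proved in [IILZ]. Reading partition functions off such Fourier series was proposed in [CLT]. The bilinear equation is used to constrain the free energy in [BGMT].

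Section 2 fixes conventions and Section 3 describes the formal solution. Section 4 constructs the exact WKB wave matrix. Section 5 proves the main theorem, and Section 6 treats saddle connections. The formal uniqueness theorem is proved in Appendix A.

## 2. The $\hbar$-deformed Painlevé I system

### 2.1 Asymptotic conventions

The arguments of $\hbar$ and of large $x$ are real numbers; this fixes all fractional powers. We write $\mathsf e_{ij}$ for the matrix units, $\sigma_1,\sigma_3$ for the Pauli matrices, $\operatorname{Up}(s)=I+s\mathsf e_{12}$ and $\operatorname{Lw}(s)=I+s\mathsf e_{21}$.

Let $f$ be holomorphic on a sector at $\hbar=0$, with values in a Banach space. We call $f$ *Gevrey*, with expansion $\hat f=\sum f_n\hbar^n$, if on that sector
$$\Big\|f-\sum_{n<N}f_n\hbar^n\Big\|\le CK^NN!\,|\hbar|^N\qquad\text{for all }N\ge0 .$$
Dependence on parameters is always holomorphic, with locally uniform estimates.

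After shrinking the domains, this property is preserved by the following operations [Bal, Ch. 4–6]:

- continuous bilinear maps, and inversion in a Banach algebra when $f_0$ is invertible;
- exponentials, and logarithms when $f_0\ne0$;
- differentiation and integration in $\hbar$ or in the parameters;
- division by $\hbar$ when $f_0=0$.

We say that $\hat f$ is *Borel summable in direction $\alpha$* if such an $f$ exists on a sector $|\arg\hbar-\alpha|<\frac\pi2+\epsilon$. By Watson's theorem $f$ is then unique and is the Borel–Laplace sum $\mathfrak s_\alpha(\hat f)$. This implies summability in the sense of [AMNO2].

### 2.2 The Lax matrix and its Stokes multipliers

The linear system is $\hbar\partial_x\Psi=L\Psi$, where
$$L=\begin{pmatrix}p&4(x-q)\\x^2+xq+q^2+\frac t2&-p\end{pmatrix},\qquad H=\frac{p^2}2-2q^3-tq .\tag{2.1}$$
Put
$$\vartheta=\frac{\frac45x^{5/2}+tx^{1/2}}\hbar,\qquad N_\infty=\begin{pmatrix}2x^{-1/4}&-2x^{-1/4}\\x^{1/4}&x^{1/4}\end{pmatrix}.$$
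For each $k\in\mathbb Z$ there is a canonical solution
$$\Phi_k=N_\infty\Big(I-\frac{H\sigma_3}{\hbar\sqrt x}+O(x^{-1})\Big)e^{\vartheta\sigma_3},\qquad \Big|\arg x-\tfrac25\big(\arg\hbar+(k-\tfrac12)\pi\big)\Big|<\tfrac{2\pi}5 .\tag{2.2}$$
It is determined by its leading asymptotics in any open sector containing the central ray. The Stokes multipliers are defined by $\Phi_{k+1}=\Phi_k\operatorname{Lw}(s_k)$ for even $k$ and $\Phi_{k+1}=\Phi_k\operatorname{Up}(s_k)$ for odd $k$. They satisfy
$$s_{k+5}=s_k,\qquad s_{k+3}=i(1+s_ks_{k+1}).\tag{2.3}$$
These are the multipliers of [LR] and [AMNO2].

When $q$ solves (1.1) and $p=\hbar\partial_tq$, the multipliers are independent of $t$. They are also unchanged by the scaling
$$T=\hbar^{-4/5}t,\qquad Q=\hbar^{-2/5}q,\qquad P=\hbar^{-3/5}p,\qquad \mathcal H=\hbar^{-6/5}H,\tag{2.4}$$
which sets $\hbar=1$. We use three published facts.

- **(P1)** Every solution $s$ of (2.3) is the set of multipliers of exactly one solution $Q$ of $Q_{TT}=6Q^2+T$. This solution is meromorphic in $T$ and, away from its poles, holomorphic in $(T,s)$ [FIKN, Kap].
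- **(P2)** The function $\exp\int\mathcal H\,dT$ is entire in $T$ and vanishes exactly at the poles of $Q$; see [LR, §1].
- **(P3)** At fixed $T$ one has $dP\wedge dQ=\frac1{2\pi i}\,d\log s_k\wedge d\log s_{k+2}$ for every $k$ [LR, §3.2].

## 3. The formal two-parameter solution

### 3.1 The spectral curve

Let $\Sigma$ be a smooth curve $y^2=4x^3+2tx+u$, with a homology basis such that $\langle A,B\rangle=1$. Uniformise it by $x=\wp(v)$, $y=\wp'(v)$, with $g_2=-2t$ and $g_3=-u$. For a cycle $\gamma$ put
$$\omega_\gamma=\oint_\gamma\frac{dx}y,\qquad\eta_\gamma=-\oint_\gamma\frac{x\,dx}y,\qquad\Pi_\gamma=\oint_\gamma y\,dx,\qquad \tau=\frac{\omega_B}{\omega_A}.$$
We identify $\gamma$ with the lattice vector $\omega_\gamma$. The equation $\Pi_A=2\pi i\nu$ defines $u(t,\nu)$ locally.

Let $F_g(t,\nu)$ be the Eynard–Orantin free energies [EO], with the Bergman kernel normalised on $A$. From [Iw1, §3] we take
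$$F_0=\frac{tu}5+\frac{\nu\Pi_B}2,\qquad\partial_tF_0=\frac u2,\qquad\partial_\nu F_0=\Pi_B,\tag{3.1}$$
$$\partial_t^2F_0=\frac{\eta_A}{\omega_A},\qquad\partial_t\partial_\nu F_0=\frac{2\pi i}{\omega_A},\qquad\partial_\nu^2F_0=2\pi i\tau .\tag{3.2}$$
Also $F_1=-\frac1{12}\log(\omega_A^6\Delta)$, where $\Delta$ is the discriminant. Let $\mathcal E=4t\partial_t+5\nu\partial_\nu$. The scaling $(x,y)\mapsto(\varsigma^2x,\varsigma^3y)$ multiplies $y\,dx$ by $\varsigma^5$, so
$$\mathcal EF_g=5(2-2g)F_g\quad(g\ne1),\qquad\mathcal EF_1=-\tfrac12 .\tag{3.3}$$

### 3.2 The formal tau function

The fast phase, and the $t$-derivative at fixed $(\nu,\rho)$, are
$$z=\frac1\hbar\Big(\rho+\frac{\Pi_B}{2\pi i}\Big),\qquad\nabla=\partial_t+\frac1{\hbar\,\omega_A}\partial_z .\tag{3.4}$$
From now on $(t,\nu,z,\hbar)$ are the independent variables, and $\rho$ is defined by (3.4).

For a series $f=\hbar^{-2}F_0+\sum_{n\ge0}\hbar^nf_n(t,\nu)$, set
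$$\Theta[f]=\sum_{k\in\mathbb Z}e^{2\pi ikz}\exp\Big(f(t,\nu+k\hbar)-f(t,\nu)-\frac{k\Pi_B}\hbar\Big)=\theta(z)+O(\hbar).$$
Here $\theta(z)=\sum_ke^{\pi ik^2\tau+2\pi ikz}$. Each coefficient of $\Theta[f]$ is a finite combination of derivatives of $\theta$. Hence
$$q[f]=-\hbar^2\nabla^2\big(f+\log\Theta[f]\big)$$
is a power series in $\hbar$ whose coefficients are holomorphic where $\theta(z)\neq0$. For $\hat F=\sum_g\hbar^{2g-2}F_g$, the product $e^{\hat F}\Theta[\hat F]$ is the series (1.2).

**Theorem 3.1** (Iwaki [Iw1, Main Theorem (i)]). *The series $\hat q=q[\hat F]$ satisfies $\hbar^2\nabla^2\hat q=6\hat q^2+t$.*

The following statement lets us recognise $\hat F$ without running the recursion. It is proved in Appendix A.

**Proposition 3.2** (Uniqueness of the free energy). *Let $f$ be as above. Suppose that $\mathcal Ef_0$ is constant, that $\mathcal Ef_n=-5nf_n$ for $n\ge1$, and that $\hbar^2\nabla^2q[f]=6q[f]^2+t$. Then $f-\hat F$ is a constant independent of $\hbar$.*

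## 4. The exact WKB wave matrix

We first attach Stokes data to a saddle-free graph. We then write down the leading WKB matrix and correct it to an exact solution with those data.

### 4.1 Stokes geometry

The turning points are the three roots of $4x^3+2tx+u$. A *Stokes curve* in direction $\alpha$ is an arc of
$$\operatorname{Im}\Big(e^{-i\alpha}\int_r^xy\,dx\Big)=0$$
issuing from a turning point $r$, oriented away from $r$. If it ends at another turning point, it is a *saddle connection*. Otherwise it tends to infinity with $\arg x\to\frac25(\alpha+k\pi)$ for some $k\in\mathbb Z/5\mathbb Z$, and we write $c\to k$.

We use the following standard facts [Str, BS, IN].

- Over all directions, at most one saddle connection joins two given turning points.
- Being saddle-free is an open condition on $(t,\nu,\alpha)$, and a saddle-free graph varies by isotopy.
- The complementary *Stokes regions* of a saddle-free graph are simply connected.
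- In a saddle-free graph, the three curves from each turning point end at the vertices of a triangle, and these triangles triangulate the pentagon of directions.

By the last fact, every direction receives a curve, and for some $k_0$ the directions $k_0\pm1$ receive exactly one each.

The preimage of a curve $c\to k$ is a loop on $\Sigma$ through the point at infinity. Let $\gamma_c$ be its class, oriented so that $\operatorname{Re}(e^{-i\alpha}\int y\,dx)$ decreases along it. For $\gamma=mA+nB$, define
$$\chi_\gamma=(-1)^{m+n}e^{-2\pi inz},\qquad X_\gamma=\chi_\gamma e^{\Pi_\gamma/\hbar}=(-1)^{m+n}e^{2\pi i(m\nu-n\rho)/\hbar}.\tag{4.1}$$
The Stokes data attached to the graph are
$$s_k=-i\sum_{c\to k}X_{\gamma_c}.\tag{4.2}$$

### 4.2 The leading WKB matrix

Assume $\theta(z)\ne0$, and let $\theta_1$ be the odd Jacobi theta function with periods $1,\tau$. Put
$$\phi(v)=\frac{\theta(z+v/\omega_A)\,\theta_1'(0)}{\omega_A\,\theta(z)\,\theta_1(v/\omega_A)}=\frac1v+\phi_0+O(v),\qquad\phi_0=\frac{\theta'(z)}{\omega_A\theta(z)}.$$
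Then $\phi(v+\gamma)=\chi_\gamma\phi(v)$. Modulo the lattice, $\phi$ has a single zero, at $-v_0$, where $v_0=\omega_Az+\frac12(\omega_A+\omega_B)$.

Set $q_0=\wp(v_0)$ and $p_0=\wp'(v_0)$. Comparing poles of elliptic functions gives
$$\phi(v)\phi(-v)=q_0-x,\qquad\frac{\phi'(v)}{\phi(v)}-\phi_0=\frac{y-p_0}{2(x-q_0)}.\tag{4.3}$$

Let $S(v)$ be the odd primitive of $y\,dx=\wp'(v)^2dv$. It satisfies $S(v+\gamma)=S(v)+\Pi_\gamma$. For $v\sim-x^{-1/2}$,
$$S=\hbar\vartheta-\tfrac u2x^{-1/2}+O(x^{-3/2}).\tag{4.4}$$

On a simply connected domain free of turning points, a *framing* is a choice of holomorphic branches of $v(x)$ and $y^{1/2}$. Given a framing, define
$$\mathbf f=\begin{pmatrix}\phi\\ \frac12(\phi'-\phi_0\phi)\end{pmatrix},\qquad N=-\sqrt8\,y^{-1/2}\big(\mathbf f(v),\ \mathbf f(-v)\big),\qquad W=Ne^{S(v)\sigma_3/\hbar}.$$

Differentiating the first identity in (4.3) gives $\det N=4$. The second shows that $L_0=yN\sigma_3N^{-1}$ is the matrix (2.1) with $(q,p)=(q_0,p_0)$. A change of framing multiplies $W$ on the right by a constant matrix:

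- changing the sign of $y^{1/2}$ multiplies it by $-I$;
- $v\mapsto v+\gamma$ multiplies it by $\operatorname{diag}(X_\gamma,X_\gamma^{-1})$;
- $v\mapsto-v$ multiplies it by $\pm i\sigma_1$.

In the *framing at infinity*, $v\sim-x^{-1/2}$ and $y^{1/2}\sim\sqrt2\,x^{3/4}$, we have $N=N_\infty(I+O(x^{-1/2}))$.

Let $c$ be a Stokes curve issuing from $r$. Given a framing near $c$, let $v_r$ be the limit of $v$ at $r$; it is a half-period. Put $\xi=S(v)-S(v_r)$. We call the framing *dominant* if $e^{-i\alpha}\xi>0$ on $c$. In a dominant framing set $\mu_c=-iX_{2v_r}$. Since $\Pi_{2v_r}=2S(v_r)$,
$$V_c:=W\operatorname{Lw}(\mu_c)W^{-1}=I-i\chi_{2v_r}\,e^{-2\xi/\hbar}N\mathsf e_{21}N^{-1}.\tag{4.5}$$
The matrix $V_c$ is the same in all dominant framings. If the framing is dominant and $v\to0$ at the infinite end of $c$, then $2v_r=\gamma_c$.

### 4.3 The Riemann–Hilbert problem

**Theorem 4.1** (Exact WKB wave matrices). *Suppose that the Stokes graph at $(t_*,\nu_*)$ in direction $\alpha$ is saddle-free, and that $\theta(z_*)\ne0$. For $(t,\nu,z)$ near $(t_*,\nu_*,z_*)$ there are Borel sums $q=q_0+O(\hbar)$ and $p=p_0+O(\hbar)$ in direction $\alpha$ with the following properties.*

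1. *The Stokes multipliers of $L$ are given by (4.2).*
2. *$H=\frac u2+\hbar\phi_0+O(\hbar^2)$.*
3. *In each framed Stokes region $D$, the system has a fundamental solution $\Psi_D=\mathfrak s_\alpha(\hat E)\,W$. The series $\hat E=I+O(\hbar)$ is independent of $D$. Its coefficients are single-valued and holomorphic away from the turning points, and the first row of $\hat E-I$ is $O(x^{-1})$ coefficientwise.*
4. *Across a Stokes curve $c$, in a dominant framing, $\Psi_{\rm left}=\Psi_{\rm right}\operatorname{Lw}(\mu_c)$.*

*Proof.* Choose a small $\delta>0$ such that all directions in $[\alpha-\delta,\alpha+\delta]$ are saddle-free. In Steps 1–4 we fix $\alpha'=\alpha\pm\delta$ and take $\hbar$ small in the sector
$$|\arg\hbar-\alpha'|<\tfrac\pi2-\tfrac\delta2 .\tag{4.6}$$

Around each turning point of the base curve take a small disc $\mathbb D_r=\{|\xi|<\text{const}\}$. Let $\Gamma$ consist of the three clockwise boundary circles, together with the parts outside the discs of the nine Stokes curves of $(t_*,\nu_*,\alpha')$.

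The contour $\Gamma$ is kept fixed when the parameters vary, and framings are continued in the parameters. A small change of $(t,\nu)$ changes $\xi$ by $o(1)(1+|x|)^{1/2}$. So on the unbounded arcs of $\Gamma$,
$$|\arg\xi-\alpha'|\le\tfrac\delta4,\qquad|\xi|\ge\text{const}\cdot(1+|x|)^{5/2}.\tag{4.7}$$

*Step 1. Local solutions.* Take a curve $c$ from $r$ and a dominant framing. Put $\zeta=(3\xi/2)^{2/3}$, which is a holomorphic coordinate on $\mathbb D_r$.

The function $\zeta^{1/2}$ is a local coordinate at $v_r$ and is odd under $v\mapsto2v_r-v$. The function $\zeta^{1/4}y^{-1/2}$ is holomorphic and nonzero in $x$. Splitting $\mathbf f$ into its even and odd parts at $v_r$ therefore gives
$$W=G(x)\,\mathbf A_0\,C,\qquad\mathbf A_0=\zeta^{-1/4}\begin{pmatrix}1&1\\\zeta^{1/2}&-\zeta^{1/2}\end{pmatrix}e^{\xi\sigma_3/\hbar},\qquad C=e^{S(v_r)/\hbar}\operatorname{diag}(1,X_{2v_r}^{-1}).$$
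Here $G$ is holomorphic near $\overline{\mathbb D}_r$ and independent of $\hbar$. It is invertible because $\det W=4$.

Consider the Airy solutions
$$\varphi_0(\zeta)=2\sqrt\pi\,\hbar^{-1/6}\operatorname{Ai}(\hbar^{-2/3}\zeta),\qquad\varphi_\pm(\zeta)=e^{\mp\pi i/6}\varphi_0(e^{\mp2\pi i/3}\zeta).$$
The three-term Airy identity reads $\varphi_+=\varphi_--i\varphi_0$. Put
$$\mathbf A_\pm=\begin{pmatrix}\varphi_\pm&\varphi_0\\\hbar\varphi_\pm'&\hbar\varphi_0'\end{pmatrix}.$$
On the arc of $\partial\mathbb D_r$ to the left ($+$) or right ($-$) of $c$, define
$$K=G\,\mathbf A_\pm\mathbf A_0^{-1}G^{-1}.$$

On each arc, the two Airy solutions used are those that decay along the two adjacent Stokes curves, and $\mathbf A_0$ is the leading term of $\mathbf A_\pm$. Thus $K$ is insensitive to the scale and order of these solutions. Starting from another curve or framing only multiplies $\zeta$ by a cube root of unity and rescales the columns of $G$. So $K$ is well defined on all three arcs.

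From each arc, $KW=G\mathbf A_\pm C$ extends holomorphically and invertibly to the whole disc. Since $\mathbf A_+=\mathbf A_-\operatorname{Lw}(-i)$, these extensions satisfy
$$(KW)_{\rm left}=(KW)_{\rm right}\operatorname{Lw}(\mu_c).\tag{4.8}$$
The Wronskian $\det\mathbf A_\pm$ equals its leading value $-2$, so $\det K=1$.

Divided by their leading terms, $\operatorname{Ai}(\mathsf x)$ and $\operatorname{Ai}'(\mathsf x)$ are Gevrey in $1/w$, where $w=\frac23\mathsf x^{3/2}$, on closed subsectors of $|\arg w|<\frac{3\pi}2$ [DLMF, §§9.7, 10.40]. On our arcs, (4.6) and (4.7) give $|\arg w|<\frac{3\pi}2-\frac\delta4$. Hence $K$ is Gevrey with constant term $I$, uniformly on the circles.

*Step 2. Solution of the Riemann–Hilbert problem.* Let $V=K$ on the circles and $V=V_c$ on the unbounded arcs. We seek $R$, holomorphic off $\Gamma$ and normalised to $I$ at infinity, with $R_{\rm left}=R_{\rm right}V$.

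By (4.5)–(4.7), on the unbounded arcs $V-I$ is bounded by a polynomial in $|x|$ times $\exp(-\text{const}\cdot(1+|x|)^{5/2}/|\hbar|)$. It is therefore Gevrey there with zero expansion. Altogether $V-I$ is Gevrey with values in $L^1\cap L^\infty(\Gamma)$, and has zero constant term.

The contour is a finite union of Lipschitz graphs. So the right boundary value $\mathcal C_-$ of the Cauchy transform $\mathcal C$ is bounded on $L^2(\Gamma)$ [Dav]. The operator $\mathcal C_Vh=\mathcal C_-(h(V-I))$ is thus Gevrey in the Banach algebra of bounded operators, and is $O(\hbar)$. For small $\hbar$ the problem is solved by
$$R=I+\mathcal C\big(R_-(V-I)\big),\qquad R_-=I+(1-\mathcal C_V)^{-1}\mathcal C_-(V-I).\tag{4.9}$$

This formula has three consequences.

- The matrix $R=I+O(\hbar)$ is Gevrey, locally uniformly off $\Gamma$. Its higher coefficients are Cauchy integrals over the circles alone.
- In closed sectors avoiding the five directions, $R=I+R_1x^{-1}+O(x^{-2})$. Here $R_1$ is Gevrey and $O(\hbar)$.
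- For fixed $\hbar$, both $R$ and $\partial_xR$ are $O(1+\operatorname{dist}(x,\Gamma)^{-2})$.

*Step 3. The Lax matrix.* In a framed region $D$, put $\Psi^\circ_D=RW$ outside the discs and $\Psi_D^\circ=R\cdot(KW)$ inside them. The boundary values agree on the circles. By (4.5) and (4.8), across a Stokes curve they differ by the constant factor $\operatorname{Lw}(\mu_c)$. By Morera's theorem each $\Psi_D^\circ$ continues to an entire function, and any two differ by a constant right factor of determinant one.

An entire function bounded by a polynomial in $|x|$ and $\operatorname{dist}(x,\Gamma)^{-1}$ has polynomial growth. To see this, apply the sub-mean inequality to the logarithm of its modulus on unit discs. The integral of $\log^+\operatorname{dist}(x,\Gamma)^{-1}$ over such discs is uniformly bounded.

Applied to $\det\Psi_D^\circ$, this shows that the determinant is a polynomial. It tends to $4$ away from the five directions, so it equals $4$. Applied again, it shows that
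$$L^\circ=\hbar(\partial_x\Psi^\circ_D)(\Psi_D^\circ)^{-1}=R\big(L_0+\hbar N_xN^{-1}\big)R^{-1}+\hbar R_xR^{-1}\tag{4.10}$$
is a traceless polynomial in $x$.

Between consecutive directions, in the framing at infinity, we have
$$\Psi^\circ_D=N_\infty Me^{\vartheta\sigma_3},\qquad M=I+O(x^{-1/2}),\qquad M_x=O(x^{-3/2}).$$
Also $N_\infty^{-1}\partial_xN_\infty=\sigma_1/4x$. Hence $L^\circ$ is conjugate to a matrix with diagonal entries $\pm\hbar\vartheta_x+O(x^{-3/2})$ and off-diagonal entries $O(x^{-1})$. This gives
$$-\det L^\circ=4x^3+2tx+O(1).\tag{4.11}$$
Moreover, (4.10) gives
$$L^\circ=x^2\mathsf e_{21}+x\big(4\mathsf e_{12}+q_0\mathsf e_{21}+[R_1,\mathsf e_{21}]\big)+O(1).$$

Put $\beta=\frac14(R_1)_{12}$, and define
$$E=\operatorname{Lw}(\beta)R,\qquad\Psi_D=\operatorname{Lw}(\beta)\Psi_D^\circ,\qquad L=\operatorname{Lw}(\beta)L^\circ\operatorname{Lw}(-\beta).$$
Then $L_{11}$ is a constant $p$, the entry $L_{12}$ has the form $4(x-q)$, and $L_{21}$ is a monic quadratic. Equation (4.11) forces $L_{21}=x^2+xq+q^2+\frac t2$. So $L$ is the matrix (2.1). Evaluating (4.10) at one point off $\Gamma$ and outside the discs shows that $q$ and $p$ are Gevrey, with leading terms $q_0$ and $p_0$.

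*Step 4. The multipliers and the Hamiltonian.* Consider the region between the directions $k-1$ and $k$, with the framing at infinity. There $\Psi_D=N_\infty(I+O(x^{-1/2}))e^{\vartheta\sigma_3}$. By (4.6), the sector between these directions contains the central ray of (2.2). Hence $\Psi_D=\Phi_k$.

To pass from $\Phi_k$ to $\Phi_{k+1}$ along a large circle, we cross each curve $c\to k$ once, from right to left. For even $k$ the framing at infinity is dominant, and $c$ contributes $\operatorname{Lw}(-iX_{\gamma_c})$. For odd $k$ a dominant framing is obtained by $v\mapsto-v$, and $c$ contributes $\operatorname{Up}(-iX_{\gamma_c})$. Multiplying these factors proves (4.2).

By (4.4),
$$(\Psi_D)_{11}=2x^{-1/4}\Big(1-\big(\tfrac u{2\hbar}+\phi_0-2\beta\big)x^{-1/2}+O(x^{-1})\Big)e^\vartheta .$$
Comparison with (2.2) gives $H=\frac u2+\hbar\phi_0-2\hbar\beta$. Since $\beta=O(\hbar)$, this proves (2).

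*Step 5. Rotation of the graph.* The graphs for $\alpha+\delta$ and $\alpha-\delta$ are isotopic, so they give the same data (4.2). By (P1), the two constructions give the same $(q,p)$ on the overlap of the two sectors (4.6).

They also give the same $\Psi_D$. Indeed, $\Psi_D$ is obtained from $\Phi_0$ by a product of matrices $\operatorname{Lw}(\mu_c)^{\pm1}$ and changes of framing, and this product depends only on the isotopy class. A given compact subset of $D$ lies in the corresponding region of both graphs, and outside the discs, once $\delta$ and the discs are small.

Thus $q$, $p$ and $E=\Psi_DW^{-1}$ are Gevrey on the union of the two sectors, which is $|\arg\hbar-\alpha|<\frac\pi2+\frac\delta2$. They are therefore Borel sums. The remaining assertions about $\hat E$ follow from the first consequence of (4.9), since the discs can be taken arbitrarily small. ∎

**Remark 4.2** (The nodal curve). The same proof applies to $y=2(x-q_0)w$, where $w^2=x+2q_0$ and $t=-6q_0^2\neq0$, provided the Stokes curves from $-2q_0$ avoid the node. One takes
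$$N=w^{-1/2}\begin{pmatrix}2&-2\\w&w\end{pmatrix},\qquad S=\tfrac45w^5-4q_0w^3,$$
and replaces $X_{2v_r}$ by $-1$. Since $N$ is regular at the node, a single disc and three curves suffice. Three multipliers equal $i$ and two vanish, which is the result of [AMNO2].

## 5. Identification with the two-parameter solution

It remains to show that the series summed in Theorem 4.1 is $\hat q$. We do this at the level of tau functions, which also yields the summability of $\hat F$.

### 5.1 The extended tau function

Put $a=\nu/\hbar$ and $b=\rho/\hbar$. The expressions (4.2) are Laurent polynomials in $e^{2\pi ia}$ and $e^{2\pi ib}$. By Theorem 4.1 they satisfy (2.3) on an open set, and hence identically.

Let $Q(T;a,b)$ be the corresponding solution given by (P1), for all $(a,b)\in\mathbb C^2$. The pair $(q,p)$ of Theorem 4.1 is its rescaling (2.4). Following [LR], define
$$\varpi=\tfrac15\big(4T\,d\mathcal H-\mathcal H\,dT+3P\,dQ-2Q\,dP\big)-2\pi i\,a\,db .$$
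By Hamilton's equations, the $dT$ component of $\varpi$ is $\mathcal H$.

**Lemma 5.1** (The extended tau function). *There is an entire function $\mathscr T(T,a,b)$, unique up to a constant factor, with $d\log\mathscr T=\varpi$.*

*Proof.* The multipliers $s_{k_0\pm1}$ are monomials. By (P3), the form $dP\wedge dQ$ at fixed $T$ is therefore an integer multiple of $2\pi i\,da\wedge db$. After rescaling, $dp\wedge dq$ is the same multiple of $2\pi i\,d\nu\wedge dz$.

To find this integer, let $\hbar\to0$. We have $p_0^2=4q_0^3+2tq_0+u$, $\partial_\nu u=4\pi i/\omega_A$ and $\partial_zq_0=\omega_Ap_0$. These give $dp_0\wedge dq_0=2\pi i\,d\nu\wedge dz$, so the integer is $1$. With Hamilton's equations it follows that
$$d\varpi=dT\wedge d\mathcal H+dP\wedge dQ-2\pi i\,da\wedge db=0 .$$

Locally in $(a,b)$, choose a point $T_0$ that is not a pole, and put $\mathscr T_0=\exp\int_{T_0}^T\mathcal H\,dT$. This function is entire in $T$ by (P2). It is jointly holomorphic, by Cauchy's formula on circles avoiding the poles.

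The form $\varpi-d\log\mathscr T_0$ is closed and has no $dT$ component, so it is independent of $T$. It is holomorphic because it is so at $T_0$. Thus $\varpi$ is locally the logarithmic differential of a holomorphic function. These local functions differ by constant factors, and they can be glued because $\mathbb C^3$ is simply connected. ∎

The proof shows that the two cycles giving $s_{k_0\pm1}$ form a homology basis. Hence the family $Q(T;a,b)$ contains every solution with $s_{k_0-1}s_{k_0+1}\ne0$.

### 5.2 The main theorem

**Theorem 5.2** (Borel summation and monodromy of the two-parameter solution). *Suppose that the Stokes graph at $(t_*,\nu_*)$ in direction $\alpha$ is saddle-free. The following hold for $(t,\nu)$ near $(t_*,\nu_*)$.*

1. *Wherever $\theta(z)\neq0$, the series $\hat q$ is Borel summable in direction $\alpha$, and*
$$\mathfrak s_\alpha(\hat q)=\hbar^{2/5}Q\big(\hbar^{-4/5}t;\,\nu/\hbar,\,\rho/\hbar\big).$$
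*Thus at fixed $(\nu,\rho)$ the sum solves (1.1), and its Stokes multipliers are (4.2).*

2. *The series $\sum_{g\ge2}\hbar^{2g-2}F_g$ is Borel summable in direction $\alpha$. Let $Z_\alpha$ be the exponential of $\hbar^{-2}F_0+F_1$ plus this Borel sum. For a suitable choice of the constant in $\mathscr T$,*
$$\hbar^{1/10}Z_\alpha(t,\nu,\hbar)=\int_0^1\mathscr T\big(\hbar^{-4/5}t,\nu/\hbar,b\big)\,db .$$
*In particular, for fixed $\hbar$, $Z_\alpha$ continues to an entire function of $(t,\nu)$.*

3. *With this continuation,*
$$\sum_{k\in\mathbb Z}e^{2\pi ik\rho/\hbar}Z_\alpha(t,\nu+k\hbar,\hbar)=\hbar^{-1/10}\,\mathscr T\big(\hbar^{-4/5}t,\nu/\hbar,\rho/\hbar\big),$$
*and the series converges locally uniformly for $(t,\nu,\rho)\in\mathbb C^3$.*

*Proof.* Let $z$ range over a thin rectangle around $[0,2]$, on which $\theta$ has no zero. By compactness, Theorem 4.1 holds there on a single sector. Since $q$ is finite, $\mathscr T$ does not vanish.

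*Step 1. Expansion of the tau function.* In the variables $(t,\nu,z,\hbar)$,
$$\varpi=\frac1{5\hbar^2}\Big(4t\,dH-H\,dt-4tH\frac{d\hbar}\hbar\Big)+\frac{3p\,dq-2q\,dp}{5\hbar}-\frac{2\pi i\nu}\hbar\,d\Big(z-\frac{\Pi_B}{2\pi i\hbar}\Big).$$
So the derivatives of $\log\mathscr T$ in $t$, $\nu$ and $z$ are $\hbar^{-2}$ times Borel sums. The remaining component is
$$\hbar\partial_\hbar\log\mathscr T=\frac{4t}{5\hbar^2}(\hbar H_\hbar-H)+\frac{3pq_\hbar-2qp_\hbar}5-\frac{\nu\Pi_B}{\hbar^2}.$$
Now $\hbar H_\hbar-H=-\frac u2+O(\hbar^2)$. By (3.1), the right-hand side is therefore $-2\hbar^{-2}F_0$ plus a Borel sum. Integrating in $\hbar$ gives
$$\log\mathscr T=\hbar^{-2}F_0+\kappa\log\hbar+\ell,\tag{5.1}$$
where $\ell=\ell_0+O(\hbar)$ is a Borel sum. The coefficient $\kappa$ is constant, because the other derivatives contain no logarithm.

At order $\hbar$, the identity $\hbar^2\nabla\log\mathscr T=H$ reads $\partial_z\ell_0=\omega_A\phi_0=\theta'/\theta$. Hence
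$$\ell_0=\log\theta(z)+f_0(t,\nu).\tag{5.2}$$

*Step 2. Fourier coefficients.* The form $\varpi$ is invariant under $b\mapsto b+1$, so this shift multiplies $\mathscr T$ by a constant. The shift is the same as $z\mapsto z+1$, so by (5.1) and (5.2) the constant is $1$. Therefore
$$\mathscr T=\sum_k\mathscr Z_k(T,a)e^{2\pi ikb},\qquad\mathscr Z_k=e^{k\Pi_B/\hbar}\int_0^1\mathscr T\,e^{-2\pi ikz}dz .\tag{5.3}$$
The coefficients are entire, and the series converges locally uniformly on $\mathbb C^3$.

Since $\int_0^1\theta\,dz=1$, we obtain $\mathscr Z_0=\hbar^\kappa e^{\mathsf f}$, where $\mathsf f-\hbar^{-2}F_0$ is a Borel sum. Let $f=\hbar^{-2}F_0+\sum_{n\geq0}\hbar^nf_n$ be the expansion of $\mathsf f$.

Under $a\mapsto a+1$, the form $\varpi$ changes by $-2\pi i\,db$. So there is a constant $C$ such that $\mathscr Z_k(T,a+1)=C\mathscr Z_{k+1}(T,a)$ for all $k$. We compute it from
$$\frac{\mathscr Z_1(T,a)}{\mathscr Z_0(T,a)}\sim e^{\Pi_B/\hbar+\pi i\tau}\sim\frac{\mathscr Z_0(T,a+1)}{\mathscr Z_0(T,a)}.$$
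The first equivalence follows from (5.2) and (5.3). The second follows from Taylor's formula and (3.1), (3.2). Thus $C=1$, and
$$\mathscr Z_k(T,a)=\mathscr Z_0(T,a+k).\tag{5.4}$$

*Step 3. Identification of the series.* The quotient $\mathscr T/\mathscr Z_0$ is a Borel sum, periodic in $z$. By (5.3) and (5.4), its $k$th Fourier coefficient is
$$\exp\big(\mathsf f(t,\nu+k\hbar)-\mathsf f(t,\nu)-k\Pi_B/\hbar\big).$$
Its expansion is therefore $\Theta[f]$. Hence $q=-\hbar^2\nabla^2\log\mathscr T$ has expansion $q[f]$. Since $q$ solves (1.1), the series $q[f]$ solves the formal equation.

The function $\mathscr Z_0$ depends only on $(T,a)$, so it is annihilated by $\mathcal E+5\hbar\partial_\hbar$. This gives $\mathcal Ef_0=-5\kappa$, and $\mathcal Ef_n=-5nf_n$ for $n\geq1$.

By Proposition 3.2, $f-\hat F$ is a constant, which we absorb into $\mathscr T$. By (3.3), $\kappa=\frac1{10}$. This proves (2), and (5.3) and (5.4) prove (3).

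Finally, the expansion of $q$ equals $\hat q$ for $z$ in the rectangle. Both have holomorphic coefficients on the connected set $\{\theta(z)\neq0\}$, so they agree there. This proves (1). ∎

For example, suppose the curves ending in the directions $-2$ and $0$ are unique, with cycles $A$ and $-B$. Then $s_{-2}=ie^{2\pi i\nu/\hbar}$ and $s_0=ie^{2\pi i\rho/\hbar}$, and (2.3) determines the other three. These are the multipliers predicted in [IM, §2.3].

### 5.3 The wave function of topological recursion

Let $\psi$ be the WKB series of [Iw1], with exponent $S(v)/\hbar$. Its divergent integrals are regularised so that $\psi=x^{-1/4}e^\vartheta(1+O(x^{-1/2}))$ coefficientwise at $v=0$. By [Iw1, Main Theorem (ii)], the series
$$\hat\Psi=\frac{\sum_ke^{2\pi ik\rho/\hbar}Z(t,\nu+k\hbar)\,\psi(x,t,\nu+k\hbar)}{\sum_ke^{2\pi ik\rho/\hbar}Z(t,\nu+k\hbar)}$$
solves the scalar equation for the first component of the Lax system, with $q=\hat q$ and $p=\hbar\nabla\hat q$.

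**Corollary 5.3** (The Voros formula). *In a saddle-free direction, $e^{-S/\hbar}\psi$ is Borel summable in each framed Stokes region. Across a Stokes curve on which $\psi$ is recessive, its sum does not jump. Across a curve on which it is dominant,*
$$\psi_{\rm left}=\psi_{\rm right}+\psi^{\circlearrowleft},$$
*where $\psi^\circlearrowleft$ is the sum of the termwise continuation of $\psi$ once counterclockwise around the turning point.*

*Proof.* The series $2\hat\Psi$ and $(\hat EW)_{11}$ solve the same scalar equation and have the same exponent. By the Riccati recursion, their ratio is independent of $x$. Letting $x\to\infty$ and using Theorem 4.1(3) shows that the ratio is $1$. Taking the zeroth Fourier coefficient gives
$$2\psi=\int_0^1\Theta[\hat F]\,(\hat EW)_{11}\,dz .\tag{5.5}$$
After removing $e^{S/\hbar}$, both factors are summable uniformly in $z\in[0,1]$. This proves summability.

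Counterclockwise continuation around $r$ sends $v$ to $2v_r-v$ and multiplies $y^{-1/2}$ by $-i$. It leaves $\hat E$ unchanged. So it takes the first column of $\hat EW$ to $\mu_c$ times the second. Theorem 4.1(4) is therefore the stated connection formula for $\hat EW$. The sum of $\Theta[\hat F]$ does not depend on $x$, so (5.5) transfers the formula to $\psi$. ∎

## 6. Crossing a saddle connection

Suppose that the Stokes graph at $(t,\nu)$ in direction $\alpha_0$ has exactly one saddle connection. Let $\gamma=mA+nB$ be the cycle lying over it, oriented so that $e^{-i\alpha_0}\Pi_\gamma>0$.

For small $\epsilon>0$ the directions $\alpha_0\pm\epsilon$ are saddle-free. Let $\mathscr T_\pm$ and $Z_\pm$ be the corresponding functions of Theorem 5.2, normalised with the same branch of $F_1$. Put
$$Y=-X_{-\gamma},\qquad\lambda=-\frac{\log(1-Y)}{2\pi i},\qquad C_\gamma=(-1)^{m+n+1}e^{\pi in^2\tau}.$$

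**Theorem 6.1** (The Stokes automorphism). *For $|Y|<1$,*
$$\mathscr T_-(T,a,b)=\exp\Big(\frac{\operatorname{Li}_2(Y)}{2\pi i}+2\pi i\,ma\lambda+\pi i\,mn\lambda^2\Big)\,\mathscr T_+(T,a+n\lambda,b+m\lambda).\tag{6.1}$$
*As $\hbar\to0$ with $\arg\hbar=\alpha_0$,*
$$\frac{Z_-}{Z_+}=1+\frac{C_\gamma}{2\pi i}\,\frac{\Pi_\gamma}\hbar\,e^{-\Pi_\gamma/\hbar}\big(1+O(\hbar)\big).\tag{6.2}$$
*Consequently, the Borel transform of $\sum_{g\geq2}\hbar^{2g-2}F_g$ cannot be continued holomorphically along the closed segment $[0,\Pi_\gamma]$. In particular, this series is not summable in direction $\alpha_0$.*

For $\gamma=B$ we have $Y=e^{2\pi i\rho/\hbar}$, and (6.1) is the formula of [IM].

*Proof.* *Step 1. The Stokes data.* Seven Stokes curves go to infinity in direction $\alpha_0$. They persist in both perturbed graphs, with the same cycles.

Two of them issue from each endpoint of the saddle connection. Call them *left* and *right*, as seen on arriving at that endpoint along the connection. Near the ramification point, choose a coordinate $w$ with $e^{-i\alpha_0}\xi=w^3$ and with $\gamma$ along the real axis. The left and right cycles then have tangent directions $e^{-\pi i/3}$ and $e^{\pi i/3}$, and they meet $\gamma$ nowhere else. Thus $\langle\gamma_c,\gamma\rangle$ equals $1$ for left curves and $-1$ for right curves. It is $0$ for the three remaining curves.

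In direction $\alpha_0+\epsilon$, the saddle connection is replaced by two curves. Each starts at one endpoint, passes the other on the left, and follows the left curve $c$ issuing from it. Its cycle is $\gamma_c-\gamma$. So in (4.2) the term of each left curve is multiplied by $1+X_{-\gamma}=1-Y$. In direction $\alpha_0-\epsilon$, the same holds for the right curves.

It follows that the data $s^-$ at the character $X$ equal the data $s^+$ at the character
$$X'_{\gamma'}=X_{\gamma'}(1-Y)^{-\langle\gamma',\gamma\rangle}.$$
By (4.1), $X'$ corresponds to $(a',b')=(a+n\lambda,b+m\lambda)$. Hence $Q_-(T;a,b)=Q_+(T;a',b')$.

*Step 2. The tau functions.* The two forms $\varpi$ now differ only in their last terms. Using $d\log Y=2\pi i\,d(nb-ma)$, we find
$$d\log\frac{\mathscr T_-(T,a,b)}{\mathscr T_+(T,a',b')}=2\pi i(a'db'-a\,db)=\lambda\,d\log Y+d\big(2\pi i\,ma\lambda+\pi i\,mn\lambda^2\big).$$
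Since $\lambda\,d\log Y=d\operatorname{Li}_2(Y)/2\pi i$, this proves (6.1) up to a constant factor.

Now take $z\in[0,1]$ and let $\hbar\to0$ with $\arg\hbar=\alpha_0$. Then
$$Y=(-1)^{m+n+1}e^{2\pi inz}e^{-\Pi_\gamma/\hbar}$$
is exponentially small. Both $\mathscr T_\pm$ are asymptotic to $\hbar^{1/10}e^{\hbar^{-2}F_0+F_1}\theta(z)$, so the constant is $1$.

*Step 3. The partition functions.* By (5.1), we have $\partial_a\log\mathscr T_+=\Pi_B/\hbar+O(1)$ and $\partial_b\log\mathscr T_+=O(1)$. Also $\Pi_\gamma=2\pi im\nu+n\Pi_B$. Expanding (6.1) to first order in $Y$ therefore gives
$$\mathscr T_-=\mathscr T_+\Big(1+\frac{Y\,\Pi_\gamma}{2\pi i\hbar}\big(1+O(\hbar)\big)\Big).$$
Integrate over $z\in[0,1]$ and use $\int_0^1\theta(z)e^{2\pi inz}dz=e^{\pi in^2\tau}$. This proves (6.2).

Suppose that the Borel transform continued along $[0,\Pi_\gamma]$. For small $\epsilon$, the two Laplace contours could then be deformed to coincide up to a point beyond $\Pi_\gamma$. This would give $\log(Z_-/Z_+)=O(e^{-(|\Pi_\gamma|+\epsilon')/|\hbar|})$ for some $\epsilon'>0$, contradicting (6.2). ∎

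**Corollary 6.2** (Large-genus asymptotics). *Suppose that no direction contains two saddle connections of $\Sigma$. Then, as $g\to\infty$,*
$$F_g=\frac{(2g-2)!}{2\pi^2}\sum_\gamma C_\gamma\,\Pi_\gamma^{2-2g}\big(1+O(g^{-1})\big),$$
*where the sum has one term for each of the at most three saddle connections.*

*Proof.* The rays through the points $\pm\Pi_\gamma$ cut a small disc $|\hbar|<\hbar_0$ into finitely many sectors. On each closed sector, $\sum_{g\geq2}\hbar^{2g-2}F_g$ has a single Borel sum. Apply Cauchy's formula on these sectors and add the results. With $N=2g-2$, this gives
$$F_g=\frac1{2\pi i}\sum_{\rm rays}\int_0^{\hbar_0e^{i\alpha_0}}\log\frac{Z_+}{Z_-}\,\frac{d\hbar}{\hbar^{N+1}}+O(\hbar_0^{-N}).$$
By (6.2), the ray through $\Pi_\gamma$ contributes $\frac{C_\gamma}{4\pi^2}N!\,\Pi_\gamma^{-N}(1+O(N^{-1}))$. The opposite ray has the same leading contribution, because $N$ is even. ∎

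Amplitudes of this form were predicted in [GM]. For $\gamma=A$, the term agrees with the large-$g$ behaviour of the conifold term $\frac{B_{2g}}{2g(2g-2)}\nu^{2-2g}$ of [IILZ], where $B_{2g}$ is the Bernoulli number.

## 7. Conclusion and outlook

We have extended the solution of the direct monodromy problem from the $0$-parameter solutions of Painlevé I to the two-parameter family, in every saddle-free direction. The summed partition function is a Fourier coefficient of the extended tau function. This accounts both for its being entire and for the convergence of (1.2). Note that in Theorem 5.2(3) the terms with large $|k|$ are analytic continuations of one Borel sum; they are not summed anew at $\nu+k\hbar$.

Two questions remain.

- We have not treated directions containing two saddle connections, and we have not proved endless continuation of the Borel transform.
- The steps of Section 4 have natural analogues for hyperelliptic curves of higher genus. Summing the corresponding free energies would also require an analogue of Proposition 3.2.

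## Appendix A. Proof of Proposition 3.2

*Step 1. The bilinear equations.* Let $\mathsf D_t^4\,h\cdot k=\partial_s^4\big(h(t+s)k(t-s)\big)\big|_{s=0}$. Put $\hat{\mathscr T}=\sum_ke^{2\pi ik\rho/\hbar}e^{f(t,\nu+k\hbar)}$ and $q=q[f]$. Differentiating at fixed $(\nu,\rho)$,
$$(\hbar^4\mathsf D_t^4+2t)\,\hat{\mathscr T}\cdot\hat{\mathscr T}=2\hat{\mathscr T}^2\big(6q^2+t-\hbar^2\nabla^2q\big).\tag{A.1}$$
By hypothesis this vanishes. Take its Fourier modes $0$ and $1$, and shift $\nu$ by $-\hbar/2$ in the latter. For $\varepsilon\in\{0,\frac12\}$ we obtain
$$\mathcal B_\varepsilon[f]:=e^{-2f}\sum_{k\in\varepsilon+\mathbb Z}(\hbar^4\mathsf D_t^4+2t)\,e^{f(t,\nu+k\hbar)}\cdot e^{f(t,\nu-k\hbar)}=0 .$$
By Theorem 3.1, the same equations hold for $\hat F$.

Write $f^\pm_k=f(t,\nu+k\hbar)\pm f(t,\nu-k\hbar)$, and let dots denote $t$-derivatives. The $k$th term of $\mathcal B_\varepsilon[f]$ is
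$$e^{f_k^+-2f}\Big\{\hbar^4\Big((\dot f_k^-)^4+6(\dot f_k^-)^2\ddot f_k^++3(\ddot f_k^+)^2+4\dot f_k^-\,\partial_t^3f_k^-+\partial_t^4f_k^+\Big)+2t\Big\}.$$
Let $h=(h_1,h_2,h_3)$ be the second derivatives of $\hbar^2f$ in $tt$, $t\nu$ and $\nu\nu$. Taylor expansion gives
$$\mathcal B_\varepsilon[f]=\beta_\varepsilon(t,h)+\hbar^2(\cdots),\qquad\beta_\varepsilon=\sum_{k\in\varepsilon+\mathbb Z}e^{k^2h_3}\big(16k^4h_2^4+48k^2h_1h_2^2+12h_1^2+2t\big).$$
The omitted part is a power series in $\hbar$ whose coefficients are holomorphic functions of the derivatives of $\hbar^2f$.

Suppose that $f-\hat F=\hbar^n\mathsf g+O(\hbar^{n+1})$ with $n\geq0$. The coefficient of $\hbar^{n+2}$ in $\mathcal B_\varepsilon[f]-\mathcal B_\varepsilon[\hat F]$ then gives
$$d_h\beta_\varepsilon\big|_{h=\operatorname{Hess}F_0}(\operatorname{Hess}\mathsf g)=0,\qquad\varepsilon=0,\tfrac12.\tag{A.2}$$

*Step 2. The kernel of (A.2).* For constant $h$, put
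$$\mathsf t(s)=e^{h_1s^2/2}\sum_ke^{k^2h_3/2+kh_2s+2\pi ikz}.$$
Let $\wp$ be the Weierstrass function of the lattice with periods $\omega=2\pi i/h_2$ and $h_3/h_2$, and let $\eta$ be the quasi-period attached to $\omega$. Then $-\partial_s^2\log\mathsf t=\wp+d$, where $d=\eta/\omega-h_1$ and the argument of $\wp$ is suitably translated.

Compute $(\mathsf D_s^4+2t)\,\mathsf t\cdot\mathsf t$ at $s=0$ in two ways: by Fourier expansion, and as in (A.1). This gives
$$\sum_{j\in\mathbb Z}e^{j^2h_3/4+2\pi ijz}\beta_{j/2\bmod1}(t,h)=2\,\mathsf t(0)^2\big(12\,d\,\wp+6d^2+\tfrac12g_2+t\big).$$

The functions $(d,g_2,g_3)$ are local coordinates on the space of $h$. By (3.2), at $h=\operatorname{Hess}F_0$ they equal $(0,-2t,-u)$. Both sides of the identity vanish there. So a variation of $h$ annihilates both $\beta_\varepsilon$ if and only if $\delta d=\delta g_2=0$.

The kernel is therefore one-dimensional. It is spanned by $\partial_\nu\operatorname{Hess}F_0=\operatorname{Hess}\Pi_B$, which is nonzero because $\partial_\nu u\neq0$.

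*Step 3. Conclusion.* We have shown that $\operatorname{Hess}\mathsf g=\Lambda\operatorname{Hess}\Pi_B$ for some holomorphic function $\Lambda$. Equivalently,
$$d(\partial_t\mathsf g)=\Lambda\,d(2\pi i/\omega_A),\qquad d(\partial_\nu\mathsf g)=\Lambda\,d(2\pi i\tau).$$
Taking exterior derivatives gives $d\Lambda\wedge d\omega_A=d\Lambda\wedge d\tau=0$. Since $(\omega_A,\tau)$ are local coordinates, $\Lambda$ is constant.

Hence $\mathsf g$ lies in the span of $1,t,\nu,\Pi_B$. These are eigenfunctions of $\mathcal E$, with eigenvalues $0,4,5,5$.

For $n=0$, the hypothesis and (3.3) give $\mathcal E^2\mathsf g=0$, so $\mathsf g$ is constant. Subtracting this constant from $f$ does not change $q[f]$. For $n\ge1$ we have $\mathcal E\mathsf g=-5n\,\mathsf g$, so $\mathsf g=0$. Induction on $n$ completes the proof. ∎
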